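# Positive scalar curvature along foliations without a transverse Riemannian structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Piazza and Zenobi defined fundamental, index and rho classes for singular foliations with positive scalar curvature along the boundary leaves, assuming that a rigid metric exists. We remove this assumption. The key step is a deformation theorem: one can stretch the leaves of any closed foliated manifold so that the failure of the holonomy to be isometric costs arbitrarily little weighted scalar curvature. It also follows that a closed manifold carrying a foliation of positive leafwise scalar curvature admits a metric of positive scalar curvature. This answers a long-standing question.

## 1. Introduction

All data are smooth, and "psc" means positive scalar curvature.

### 1.1 Known results

Let $X$ be a compact manifold with boundary $M$ and boundary defining function $x$. Let $\mathcal H$ be a foliation transverse to $M$, and let $F\subset\mathcal H\cap TM$ be a foliation of $M$. Consider the vector fields $V$ tangent to $\mathcal H$ with $V|_M\in F$ and $Vx\in x^2C^\infty(X)$. They are the sections of a Lie algebroid $\mathcal A={}^FT\mathcal H$. An *admissible metric* is a metric on $\mathcal A$. Depth-one stratified spaces correspond to $\mathcal H=TX$ with $F$ a fibration.

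The main theorem of Piazza and Zenobi, in its foliated form [PZ, §13.5], assumes that $\mathcal H$ and $F$ are spin and that the admissible metric is *rigid* and psc along $F$. The Dirac operator is then fully elliptic and defines classes
$$\sigma_{nc}\in K_*(C^*({}^FT\mathcal H^{NC})),\qquad \operatorname{Ind}\in K_*(C^*(\operatorname{Hol}(X,\mathcal H)|_{\mathring X})).$$
If the metric is psc everywhere, then $\operatorname{Ind}=0$ and a rho class lifts $\sigma_{nc}$.

Rigidity forces $F$ to be a Riemannian foliation inside the leaves of $\mathcal H\cap TM$. As noted in [PZ], rigid metrics therefore need not exist. The later work [BPR1, BPR2, St] adds real K-theory, existence theorems and a Stolz sequence, but treats fibrations.

The same obstacle underlies an old question: *if a closed manifold has a psc foliation, does it have a psc metric?* See [Zh, Remark 0.3]. The question is still listed as open in September 2026 [Ch].

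The answer is easily yes for Riemannian foliations. Gromov outlined an approach in codimension one [Gr1, p. 193]. Zhang proved it for simply connected manifolds of dimension at least 5 [Zh, Corollary 0.4]. Index obstructions and metric inequalities are known under spin hypotheses [Co, Zh, BH, SuY, Ch, CS].

### 1.2 New results

Fix a collar in which $\mathcal H$ is a product. Then $\mathcal A|_M=F\oplus E$, where $E\cong\mathbb R\oplus(\mathcal H\cap TM)/F$ is the kernel of the anchor. Call an admissible metric *split* if $F\perp E$ over $M$. Split metrics always exist. Rigid metrics are split, and their $E$-part is parallel for the Bott connection.

**Theorem A.** *Let $(X,\mathcal H,F)$ be as above, and let $g_0$ be any psc metric on $F$.*

1. *There is a split admissible metric $G$ that is psc on a neighbourhood of $M$, including $M$.*
2. *Suppose $\mathcal A$ has a spin structure. Then the Dirac operator of $G$ is fully elliptic. One can choose $G$ in a homotopy class of such metrics that depends only on the path component of $g_0$ among psc metrics on $F$. Here homotopies are through metrics with fully elliptic Dirac operator. This defines classes $\sigma_{nc}(g_0)$ and $\operatorname{Ind}(g_0)$.*
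3. *Every split admissible metric $G'$ that restricts to $g_0$ and is psc along $M$ has these same classes. This includes all rigid metrics extending $g_0$. If $G'$ is psc on $X$, then $\operatorname{Ind}(g_0)=0$ and $\rho(G')$ lifts $\sigma_{nc}(g_0)$.*

**Theorem B.** *Let $F\subset\mathcal H$ be foliations of a closed manifold $M$. If $F$ admits a psc metric, so does $\mathcal H$. In particular, a closed manifold with a psc foliation admits a psc metric.*

Theorem B has no hypothesis on dimension, codimension, fundamental group or spin structure. Every obstruction to psc on $M$, including the minimal hypersurface and Seiberg–Witten obstructions, therefore obstructs psc foliations.

Both theorems follow from a deformation theorem. Let $(M,F)$ be a closed foliated manifold with leaves of dimension $p\ge1$. Until §6, vector fields, forms and Riemannian metrics are taken along $F$.

A *state* is a pair $(g,\delta)$, where $g$ is a metric and $\delta V=\operatorname{div}_gV+\theta(V)$ for a 1-form $\theta$, not necessarily closed. Its weighted scalar curvature is
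$$R(g,\delta)=\operatorname{scal}_g-2\operatorname{div}_g\theta-|\theta|^2 .$$
Let $E$ be a real vector bundle with a flat connection $\nabla$ along $F$. For a metric $\varphi$ on $E$, put
$$e_g(\varphi)=\tfrac14|\nabla\varphi|^2_{g,\varphi},\qquad \alpha_\varphi=\tfrac12\operatorname{tr}(\varphi^{-1}\nabla\varphi).$$

**Theorem C.** *Let $(g_0,\delta_0)$ be a state, $R_0=R(g_0,\delta_0)$, and $\varepsilon>0$. There are a smooth path of states $(g_t,\delta_t)$, $0\le t\le1$, and a metric $\varphi$ on $E$ such that, pointwise,*
$$g_t\ge g_0,\qquad R(g_t,\delta_t)\ge R_0-\varepsilon,\qquad R(g_1,\delta_1)-e_{g_1}(\varphi)\ge R_0-\varepsilon .$$
*If $R_0>\varepsilon$, one can also arrange that $R(g_1,\operatorname{div}_{g_1}+\alpha_\varphi+d\tau)>e_{g_1}(\varphi)$ for some $\tau\in C^\infty(M)$.*

### 1.3 Method and credit

We solve a capillary-type equation on large pieces of the universal covers of the leaves, and stretch the metric where the solution is steep. These pieces do not embed in $M$. We therefore stretch by a small amount in one chart at a time, solving the equation again after each step. The main point is that the step size does not depend on the derivatives of the current metric.

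Capillary regularisation and the absorption of divergence terms come from Schoen and Yau's use of Jang's equation [SY]. Varying the metric with the measure fixed is due to Perelman [Pe]. The level-set computation is in the spirit of Gromov's $\mu$-bubbles [Gr2], and §5.2 uses Agmon's weighted estimate. As I recall, iterated smooth graph deformations also appear in 2026 preprints of OpenAI on inessentiality and Urysohn width. No result from those preprints is used.

## 2. Two lemmas

The definition of $R$ gives
$$R(g,\delta-\tfrac12V^\flat)=R(g,\delta)+\delta V-\tfrac14|V|^2. \tag{1}$$
In particular, $R$ is concave in $\delta$.

**Lemma 1.** *Let $(g,\delta)$ be a state, and let $u$ be a function with $s=|du|>0$. Put $n=\nabla u/s$, and let $d^T$ denote the differential along the level sets of $u$. Let $j,\psi$ be functions with $0\le b:=j\psi\le\frac12$. Set*
$$\beta=\delta(jn),\qquad Z=(\psi\beta+j\,n\psi-\psi\,nj)\,n,$$
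$$g'^{-1}=g^{-1}-b\,n\otimes n,\qquad \delta'=\delta+\tfrac12g'(Z,\cdot).$$
*Then, with norms taken in $g$,*
$$R(g',\delta')-R(g,\delta)\ge\psi\,n\beta+(n\psi)(nj)+\frac{\langle d^Ts,d^Tb\rangle}{s(1-b)}-|db|^2-\tfrac12|Z|^2 .$$

*Proof.* Locally $g=N^2du^2+\gamma_u$ with $N=1/s$. Let $II$ and $H_0$ be the second fundamental form and the mean curvature of the level sets. The Gauss and Riccati equations give
$$\operatorname{scal}_g=\operatorname{scal}_\gamma-2\Delta_\gamma N/N-2nH_0-H_0^2-|II|^2 .$$
On fields tangent to the level sets, $\delta$ restricts to $\delta^T=\operatorname{div}_\gamma+\theta^T+d^T\log N$. With $H=\delta n=H_0+\theta(n)$ we obtain
$$R(g,\delta)=R(\gamma,\delta^T)-|d^T\log s|^2-2nH-H^2-|II|^2 .$$

Replace $g$ by $g'$ while keeping $\delta$ fixed, and put $a=\sqrt{1-b}$. Then $\gamma$ and $\delta^T$ are unchanged, while $s,n,II,H$ become $as,\ an,\ aII,\ aH+na$. Hence
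$$R(g',\delta)-R(g,\delta)=\delta\big(\delta(bn)n\big)+b\,nH+(na)^2+b|II|^2+\frac{\langle d^Ts,d^Tb\rangle}{s(1-b)}-\frac{|d^Tb|^2}{4(1-b)^2}.$$
We have $\delta(bn)=\psi\beta+j\,n\psi$ and $n\beta=j\,nH+\delta((nj)n)$. So the first two terms on the right add up to $\delta Z+\psi\,n\beta+(n\psi)(nj)$. Now apply (1) for $g'$ with $V=-Z$, and use $|Z|^2_{g'}\le2|Z|_g^2$. ∎

From now on,
$$j(s)=\int_0^s(1+t^2)^{-3/4}dt,\qquad J(u)=j(|du|)\frac{\nabla u}{|du|}.$$
The field $J$ depends smoothly on $du$, also at $du=0$. For $s\ge0$ we have $j<3$ and $0<j'\le1$. Moreover,
$$j\ge\tfrac12,\qquad 1\le \frac{j}{sj'}\le6\sqrt s\qquad\text{for } s\ge1. \tag{2}$$

**Lemma 2.** *Consider a closed manifold with a state $(g,\delta)$. Let $\kappa>0$, and let $f$ be smooth with $0\le f\le K$. Then $\delta J(u)=\kappa(u-f)$ has a unique smooth solution. It satisfies $0\le u\le K$ and depends smoothly on parameters.*

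*Proof.* The equation has the form $a^{ik}(du)\nabla_i\nabla_ku+\theta(J)=\kappa(u-f)$. The eigenvalues $j'$ and $j/s$ of $a^{ik}$ are positive and at most $3/s$. The maximum principle gives uniqueness and the bounds on $u$.

At a positive maximum of $s=|du|$ we have $\nabla^2u(\nabla u,\cdot)=0$. Differentiating the equation along $\nabla u$ at that point and commuting derivatives gives
$$\kappa(s^2-\langle du,df\rangle)\le Cs,$$
where $C$ depends on the curvature and on $\nabla\theta$. So $du$ is bounded a priori, and the equation is uniformly elliptic on solutions.

The Hölder gradient estimate and Schauder theory [GT, Chapters 13 and 6] give all higher estimates. The linearisation has zeroth-order coefficient $-\kappa$, so it is invertible. The continuity method for $tf$ and the implicit function theorem finish the proof. ∎

## 3. Sheets

Fix $g_0$ and a metric $\varphi_0$ on $E$. Distances are leafwise and refer to $g_0$. Constants $C_0$ depend only on $(M,F,g_0,E,\varphi_0)$ and may grow from line to line. Let $D$ be large.

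Fix finitely many foliation charts $B\times\Sigma$, with $B$ a ball, each relatively compact in a larger chart. Choose compact sets $\Sigma'\subset\Sigma$ such that the sets $B\times\Sigma'$ cover $M$. Fix functions compactly supported in the charts whose squares sum to $1$.

For $z_0\in\Sigma'$, let $(\widetilde L,o)$ be the universal cover of the leaf through $(0,z_0)$. Choose a smooth function $r$ on $\widetilde L$ with $|r-\operatorname{dist}(o,\cdot)|\le1$ and $|dr|\le2$. Let $\Omega$ be the union of the lifted plaques that meet the ball of radius $7D$ about $o$. By bounded geometry there are at most $e^{C_0D}$ such plaques.

Since $\widetilde L$ is simply connected, the Reeb product lemma [CC, §11.4] applies. It extends the covering map on any relatively compact domain $\Omega'\supset\overline\Omega$ to a local diffeomorphism
$$\pi:\Omega'\times O\to M,\qquad \pi(o,z)=(0,z).$$
Here $O\subset\Sigma$ is a neighbourhood of $z_0$, and each $\Omega'\times\{z\}$ is mapped into a leaf. We call $\Omega\times O$ a *sheet* and $\Omega\times\{z\}$ a *slice*.

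Take $\Omega'$ so large that loops in $\Omega$ contract in $\Omega'$. Then every slice lifts to the universal cover of its leaf. Shrink $O$ so that $\pi$ is injective on each set (lifted plaque)$\times O$, and so that lengths on different slices agree up to a factor $2$. Functions on $\Omega$ are extended independently of $z$.

For each chart, choose finitely many sheets and functions $0\le\rho_i\in C_c^\infty(O_i)$ with $\sum\rho_i\le1$, with equality on $\Sigma'$. After refining the cover, at most $\dim M+1$ of the $\rho_i$ are nonzero at any point. Let $Y$ be the disjoint union of all the chosen sheets, and let $\rho:Y\to[0,1]$ be the resulting function. For functions and tensors on $Y$, put
$$\langle y\rangle(x)=\sum_{x'\in\pi^{-1}(x)}\rho(x')\,y(x').$$
This is smooth if $y$ is smooth and supported in $\{r\le6D\}$. For vector fields of this kind $\delta\langle V\rangle=\langle\delta V\rangle$, because $\rho$ is constant on slices.

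The sheets have the following properties.

- **(S1)** Slices have diameter at most $32D$, the map $\pi$ has multiplicity at most $e^{C_0D}$ on each slice, and $\langle1\rangle\le e^{C_0D}$.
- **(S2)** Every $x\in M$ has a preimage with $\rho\ge1/C_0$ whose unit ball in its slice lies in $\{r\le D\}$.
- **(S3)** $\pi^*E$ has a metric $\varphi_Y$, parallel along slices, with $e^{-C_0D}\varphi_0\le\varphi_Y\le e^{C_0D}\varphi_0$.

For (S1), the multiplicity is at most the number of plaques. The points $(0,z)$ of a chart are uniformly separated in each leaf, so at most $e^{C_0D}$ of them lie within $32D$ of $x$. For each such $z$ the weights sum to at most $1$. For (S2), lift a path in a plaque from $(0,z)$, $z\in\Sigma'$, to $x$. For (S3), transport $\varphi_0$ from $(o,z)$.

Given $L\ge1$, put $K=LD/8$. Choose a function $f$ of $r$ with
$$0\le f\le K,\qquad f=K\text{ on }\{r\le D\},\qquad f=0\text{ on }\{r\ge2D\},\qquad |df|_{g_0}\le L .$$
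For a function $U$ on $Y'=\{r\le3D\}$, define the following function on $M$:
$$\mathcal E_g(U)=\big\langle \mathbf 1_{Y'}\,(|dU|_g-3)_+^2\big\rangle .$$

## 4. Stretching

**Proposition 3.** *Let $\varepsilon,\Gamma>0$ and $L\ge1$. For all large $D$ there are a smooth path of states $(g_t,\delta_t)$ and a smooth function $U$ on $Y'$ such that*
$$g_t\ge g_0,\qquad R(g_t,\delta_t)\ge R_0-\varepsilon,\qquad |U-f|\le K/4,$$
$$R(g_1,\delta_1)\ge R_0-\varepsilon+e^{\Gamma D}\,\mathcal E_{g_1}(U).$$

*Proof.* With $C_0$ as in (S1), put
$$c=\frac{\varepsilon}{2p},\qquad\kappa=\frac c{L^2},\qquad\Lambda=\Gamma+C_0+1,\qquad\mu=64\Lambda,$$
$$S(g,\delta)=R(g,\delta)-c\operatorname{tr}_gg_0 .$$
Then $S\le R$ and $S(g_0,\delta_0)=R_0-\varepsilon/2$.

We use a small step size $\eta>0$. Constants $C_1$ may depend on $\varepsilon,L,\Gamma$ and the fixed data, but not on $D$. Constants $C$ may also depend on $D$ and on the sheets. **No constant depends on $\eta$ or on the current state $(g,\delta)$**, of which we assume only that $g\ge g_0$.

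**(a) Cutoffs.** Smooth the function $e^{-\Lambda(r-3D)_+}$ and cut it off on $4D-1\le r\le4D$. This gives a function $w$ with $w=1$ on $Y'$, $w=0$ on $\{r\ge4D\}$, and $|dw|_{g_0}\le C_1(w+e^{-\Lambda D})$.

Multiply $w$ by the restrictions of the fixed partition functions to the individual lifted plaques. Over all sheets, this gives functions $\chi_1,\dots,\chi_m$ such that $\pi$ is injective near each support, and
$$\sum\chi_k^2=w^2,\qquad\sum|d\chi_k|^2_{g_0}\le C_1(w^2+e^{-\Lambda D}). \tag{3}$$

Choose $A\ge1$ with $26C_1/A\le\kappa/4$ for this $C_1$. For $j\in[0,3]$, put $h(j)=0$ if $j\le j(1)$, and $h(j)=\exp(-9A/(j-j(1)))$ otherwise. Then $0\le h\le1$ and $Ah\le h'\le C_1$. Set
$$\ell(s)=h(j(s))\sqrt s .$$

Choose cutoffs $\xi_1,\xi_2$ with values in $[0,1]$ as follows. The function $\xi_1$ equals $1$ near $\{r\le4D\}$ and is supported in $\{r\le5D\}$. The function $\xi_2$ equals $1$ on $\{r\le5D\}$ and is supported in $\{r\le6D\}$. Put
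$$\varpi=\xi_1+\eta,\qquad\omega=\xi_2\varpi,\qquad\hat\delta V=\varpi^{-1}\delta(\varpi V).$$
Near $\{r\le4D\}$ we have $\hat\delta=\delta$ and $\omega\ge1$. For every vector field $V$ along the slices,
$$\delta\langle\omega V\rangle=\langle\omega\,\hat\delta V\rangle+\eta\langle V\xi_2\rangle. \tag{4}$$

Embed each $\Omega$ as an open subset of a closed $p$-manifold, for instance the double of a larger domain. Extend $f$ by $0$. Given a state on $M$, extend $(g,\hat\delta)$ from $\{r\le6D\}$ by interpolating with a fixed state, using a fixed cutoff. Lemma 2, applied to every slice, gives a smooth function $u$ on $Y$ with
$$0\le u\le K,\qquad\hat\delta J(u)=\kappa(u-f)\quad\text{on }\{r\le6D\}. \tag{5}$$

**(b) One step.** A *cycle* starts from a state $(g^0,\delta^0)$ and consists of $m$ steps. In step $k$, solve (5) for $(g^{k-1},\delta^{k-1})$ and call the solution $u_k$. Using the metric $g^{k-1}$, put
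$$s_k=|du_k|,\quad j_k=j(s_k),\quad J_k=J(u_k),\quad v_k=u_k-f,\quad G_k=\chi_k^2h'(j_k)|dj_k|^2 .$$

Apply Lemma 1 with $u=u_k$, $j=j_k$ and $\psi=\eta\rho\chi_k^2h(j_k)$. By (5), $\beta=\kappa v_k$. The modification is supported in the compact set $\operatorname{supp}(\rho\chi_k)\cap\{s_k\ge1\}$, near which $\pi$ is an embedding. It therefore defines a smooth state $(g^k,\delta^k)$ on $M$ with $g^k\ge g^{k-1}$. Write $S^k=S(g^k,\delta^k)$.

We estimate the terms of Lemma 1 on $\{s\ge1\}$, omitting the index $k$. The quantity $c\operatorname{tr}_gg_0$ decreases by
$$cb\,|n|^2_{g_0}\ge\tfrac12\kappa\psi\,(nf)^2 .$$
Adding $\psi\,n\beta=\kappa\psi(s-nf)$ gives at least
$$\kappa\psi\,(s-\tfrac12)\ge\tfrac12\kappa\eta\rho\chi^2\ell(s).$$

Let $\partial$ denote either $n$ or $d^T$. The inequality $h'\ge Ah$ gives
$$\langle\partial\psi,\partial j\rangle\ge\eta\rho\Big(\tfrac12\chi^2h'|\partial j|^2-\frac2Ah\,|d\chi|^2_{g_0}\Big).$$
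Also $\langle d^Ts,d^Tb\rangle/s\ge\frac{j}{sj'}\langle d^Tj,d^T\psi\rangle$. By (2), the second and third terms in Lemma 1 therefore sum to at least
$$\eta\rho\Big(\tfrac12G-\frac{26}A|d\chi|^2_{g_0}\,\ell(s)\Big).$$

Finally, $h+h'\le C\sqrt{h'}$ and $|\beta|\le\kappa K$. Hence $|db|+|Z|\le C\eta\rho(1+\sqrt G)$.

Put $\mathcal G=\sum_k\langle G_k\rangle$. Summing over the cycle gives, for small $\eta$,
$$S^m-S^0\ge\eta\sum_k\Big\langle\Big(\frac\kappa2\chi_k^2-\frac{26}A|d\chi_k|^2_{g_0}\Big)\ell(s_k)\Big\rangle+\frac\eta3\mathcal G-C\eta^2. \tag{6}$$
The same bounds give
$$g^0\le g^k\le g^m\le(1+C\eta)g^0,\qquad|\delta^m-\delta^k|\le C\eta(1+\mathcal G). \tag{7}$$

**(c) Two divergence inequalities.** Put
$$W_k=s_k+\cosh\mu v_k,\qquad W=\sum_kW_k,$$
$$\Delta=\sum_k\big[\kappa(u_k-u_1)^2+(j_k-j_1)(s_k-s_1)\big]\ge0 .$$
Define vector fields on $M$ by
$$V_k=\langle\omega\sinh(\mu v_k)J_k\rangle,\qquad V'=\sum_k\langle\omega(u_k-u_1)(J_k-J_1)\rangle .$$
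They have norm at most $C$, since $|v_k|\le K$ and $|J_k|\le3$.

We have $|J_kf|\le3L$ and $2js\ge s-1$. So (5) gives
$$\hat\delta^{k-1}\big(\sinh(\mu v_k)J_k\big)=\kappa v_k\sinh\mu v_k+\mu\cosh(\mu v_k)(j_ks_k-J_kf)\ge W_k-C_1 .$$
Together with (4), (7) and (S1), this yields
$$\delta^mV_k\ge\langle\omega W_k\rangle-C_1e^{C_0D}-C\eta(1+\mathcal G). \tag{8}$$

Next, $du_k(J_k)=j_ks_k$, and (7) gives $du_k(J_l)\le(1+C\eta)s_kj_l$. Thus
$$(du_k-du_1)(J_k-J_1)\ge(j_k-j_1)(s_k-s_1)-C\eta W .$$
Subtract the equations (5) for $u_k$ and $u_1$, and use (4) and (7) again. We obtain
$$\delta^mV'\ge\langle\omega\Delta\rangle-C\eta\big(1+\mathcal G+\langle\omega W\rangle\big). \tag{9}$$

The discrepancy between the steps is measured by
$$\mathcal D=\Big\langle\omega\Big(\Delta+\sum_k|\ell(s_k)-\ell(s_1)|+\sum_k|\cosh\mu v_k-\cosh\mu v_1|\Big)\Big\rangle .$$
For every $\sigma>0$ there is a constant $C_\sigma$, independent of $\eta$ and of the state, with
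$$\mathcal D\le\sigma\langle\omega W\rangle+C_\sigma\langle\omega\Delta\rangle. \tag{10}$$
To see this, note that $\ell(s)\le\sqrt s$. This handles the $\ell$-terms when $\max(s_k,s_1)$ is large. When both are bounded, use the uniform continuity of $\ell$, the strict monotonicity of $j$, and $W\ge1$. The $\cosh$-terms are at most $C|u_k-u_1|\le C\sqrt\Delta$.

**(d) One cycle.** Replace $\ell(s_k)$ by $\ell(s_1)$ in (6) and use (3). This gives
$$S^m-S^0\ge\eta\Big[\frac\kappa4\langle w^2\ell(s_1)\rangle+\frac13\mathcal G-C_1e^{-\Lambda D}\langle\omega W_1\rangle-C\mathcal D\Big]-C\eta^2. \tag{11}$$

We now construct a function whose energy is controlled by the positive terms. Choose a cutoff $\zeta(j)\in[0,1]$ equal to $1$ for $j\le j(2)$ and to $0$ for $j\ge j(3)$. Then $\zeta'^2\le C_1h'$. Choose a smooth function $T$ with $T(v)=v$ for $|v|\le K/8$, with $|T|\le K/4$, and with $0\le T'\le1$. Put
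$$\tilde u_k=f+\zeta(j_k)T(v_k).$$
Then
$$d\tilde u_k=\zeta T'\,du_k+(1-\zeta T')\,df+T\zeta'\,dj_k .$$
The first term has norm at most $3$. The second vanishes unless $s_k\ge2$ or $|v_k|\ge K/8$. Since $\mu K/8\ge\Lambda D$, we get
$$(|d\tilde u_k|_{g^m}-3)_+^2\le C_1\big(\ell(s_k)+e^{-\Lambda D}\cosh\mu v_k+D^2h'(j_k)|dj_k|^2\big).$$

On $Y'$ put $\tilde u=\sum\chi_k^2\tilde u_k$. Then $|\tilde u-f|\le K/4$, and
$$d\tilde u=\sum\chi_k^2\,d\tilde u_k+\sum(\tilde u_k-\tilde u_1)\,d(\chi_k^2).$$
Since $j'\le1$, we have $|\tilde u_k-\tilde u_1|^2\le C\Delta$. By convexity,
$$\mathcal E_{g^m}(\tilde u)\le C_1D^2\big(\langle w^2\ell(s_1)\rangle+\mathcal G\big)+C_1e^{-\Lambda D}\langle\omega W_1\rangle+C\mathcal D. \tag{12}$$

Put $\sigma=e^{-\Lambda D}/m$, and combine (10), (11) and (12). There are constants $a=1/(C_1D^2)$, $a_1=C_1e^{-\Lambda D}$ and $a_2=C$ such that
$$S^m-S^0\ge\eta\Big[a\,\mathcal E_{g^m}(\tilde u)+\tfrac14\mathcal G-a_1\langle\omega W_1\rangle-\sigma\langle\omega W\rangle-a_2\langle\omega\Delta\rangle\Big]-C\eta^2 .$$

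We end the cycle by replacing $\delta^m$ with $\delta^m-\frac\eta2V^\flat$, where
$$V=a_1V_1+2\sigma\sum_kV_k+a_2V' .$$
By (1), this adds at least $\eta\,\delta^mV-C\eta^2$ to $S$. By (8) and (9),
$$\delta^mV\ge a_1\langle\omega W_1\rangle+2\sigma\langle\omega W\rangle+a_2\langle\omega\Delta\rangle-C_1e^{(C_0-\Lambda)D}-C\eta\big(1+\mathcal G+\langle\omega W\rangle\big).$$
Fix $\eta$ small. The error terms containing $\mathcal G$ and $W$ are then absorbed by $\frac14\mathcal G+\sigma\langle\omega W\rangle$, and
$$S^{\rm end}-S^0\ge\eta\big[a\,\mathcal E_{g^m}(\tilde u)-C_1e^{-(\Gamma+1)D}\big]. \tag{13}$$
The choice of $\eta$ does not depend on the initial state of the cycle.

**(e) Iteration.** Starting from $(g_0,\delta_0)$, perform $\lceil e^{\Gamma D}/(a\eta)\rceil$ cycles, and call the result $(g_1,\delta_1)$. Let $U$ be the average of the functions $\tilde u$ from these cycles. The energy $\mathcal E_g(U)$ is convex in $U$ and nonincreasing in $g$. Summing (13) therefore gives
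$$S(g_1,\delta_1)\ge R_0-\frac\varepsilon2+e^{\Gamma D}\mathcal E_{g_1}(U)-C_1D^2e^{-D}.$$
For large $D$, the last term is at most $\varepsilon/2$ in absolute value.

To obtain the path, repeat the construction with $t\rho$ in place of $\rho$, keeping all constants and the number of cycles. The estimates used only $0\le\rho\le1$ and the upper bound for $\langle1\rangle$, so they still hold. By Lemma 2 the result is smooth in $t$. At $t=0$ the state is not modified. ∎

## 5. Proof of Theorem C

### 5.1 The metric on $E$

We will choose $\lambda\in(0,\frac14]$ small, then $L$ large, then $\Gamma$, and finally $D$ large. Apply Proposition 3 with $\varepsilon/2$, and write $g=g_1$ and $\mathcal E=\mathcal E_g(U)$.

Choose a cutoff $\xi$ equal to $1$ on $\{r\le2D\}$ and supported in $\{r<3D\}$, with $|d\xi|_{g_0}\le1$. Define
$$\varphi=\langle\xi e^{\lambda U}\varphi_Y\rangle .$$
We have $U\ge3K/4$ on $\{r\le D\}$, $U\le K/4$ on $\operatorname{supp}d\xi$, and $U\le5K/4$ throughout. By (S2) and (S3),
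$$\varphi\ge e^{3\lambda K/4-C_0D}\varphi_0 .$$
Since $\varphi_Y$ is parallel, every $g$-unit vector $n$ satisfies the inequality of quadratic forms
$$\pm\nabla_n\varphi\le3\lambda\varphi+\big\langle\big(\lambda\xi(|dU|_g-3)_++|d\xi|_g\big)e^{\lambda U}\varphi_Y\big\rangle .$$
By (S1), (S3) and Cauchy–Schwarz,
$$e_g(\varphi)\le C_0\lambda^2+e^{(C_0-\lambda L/8)D}+e^{(C_0+\lambda L/8)D}\,\mathcal E .$$

Take $C_0\lambda^2\le\varepsilon/4$, then $\lambda L/8>C_0$, and then $\Gamma=C_0+\lambda L/8+1$. For large $D$ we obtain
$$R(g,\delta_1)-e_g(\varphi)\ge R_0-\varepsilon+e^D\mathcal E. \tag{14}$$
This proves the first assertion.

### 5.2 The function $\tau$

Suppose $\sigma:=\min R_0-\varepsilon>0$, and require in addition that $144\lambda^2\le\sigma/2$. Put
$$\delta_\varphi=\operatorname{div}_g+\alpha_\varphi,\qquad Q=R(g,\delta_\varphi)-e_g(\varphi),\qquad Pv=-4\delta_\varphi\nabla v+Qv .$$
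By (1), every $v>0$ satisfies
$$R(g,\delta_\varphi+2\,d\log v)-e_g(\varphi)=Pv/v .$$
It therefore suffices to find a smooth $v>0$ with $Pv>0$.

**Claim.** *For $\nu\ge0$, every bounded solution of $(P+\nu)v=0$ on the universal cover $\widetilde L$ of a leaf vanishes.*

In a parallel frame over $\widetilde L$, put $dm=\sqrt{\det\varphi}\;d\mathrm{vol}_g$. The divergence of this measure is $\delta_\varphi$. Let $I(x)$ be the integral of $v^2dm$ over the unit $g_0$-ball about $x$. Since $M$ is compact, $\varphi$ is comparable to $\varphi_0$ and $g$ is comparable to $g_0$. Hence, for a fixed base point $x_0$,
$$I(x)\le C'e^{C_0\operatorname{dist}(x_0,x)}, \tag{15}$$
with $C'$ independent of $x$.

Lift the slice given by (S2) to $\widetilde L$, so that the chosen preimage maps to $x$. Pull $v$ and $m$ back to this slice. Integrating (1) by parts and using (14), we find for $y$ supported in $\{r<3D\}$ that
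$$\int(4|dy|^2+Qy^2)\,dm\ge\int\big(\sigma+(|dU|-3)_+^2\big)y^2\,dm .$$
Take $y=\xi e^{\lambda U}v$. By the equation for $v$, the left side is at most
$$4\int|d(\xi e^{\lambda U})|^2v^2dm\le8\int(\lambda^2\xi^2|dU|^2+|d\xi|^2)e^{2\lambda U}v^2dm .$$
Our choice of $\lambda$ gives $8\lambda^2|dU|^2\le\sigma/2+(|dU|-3)_+^2$. Therefore
$$\int_{r\le D}v^2dm\le\frac{16}\sigma e^{-\lambda K}\int_{r\le3D}v^2dm .$$
By (S1) and bounded geometry, for large $D$,
$$I(x)\le e^{(C_0-\lambda L/8)D}\sup_{\operatorname{dist}(x,x')\le32D}I(x').$$
We may assume that $L$ was chosen with $\lambda L/8>33C_0$. Iterating this inequality and using (15) gives $I=0$. The claim follows.

Fix $\nu_1>\max|Q|$. There is a constant $C'$ such that
$$\sup|v|\le C'\sup|(P+\nu)v| \tag{16}$$
for all leaves, all $\nu\in[0,\nu_1]$, and all $v\in C_b^{2,1/2}(\widetilde L)$.

Indeed, suppose not. Then there are functions $v_i$ and points $x_i$ with $\sup|v_i|=1$, $|v_i(x_i)|\ge\frac12$ and $(P+\nu_i)v_i\to0$ uniformly. Pass to a subsequence so that $\nu_i$ converges and the images of $x_i$ converge to some $x\in M$. The Reeb maps of §3 pull the $v_i$ back to larger and larger balls in the universal cover of the leaf through $x$, and the coefficients converge there. Elliptic estimates give a nonzero bounded limit solution, contradicting the claim.

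The equation $(P+\nu_1)v=y$ is solvable on each $\widetilde L$ by exhaustion, with constants as barriers. By (16), Schauder estimates and the continuity method, $P+\nu:C_b^{2,1/2}\to C_b^{0,1/2}$ is invertible for all $\nu\in[0,\nu_1]$.

Let $v_\nu=(P+\nu)^{-1}1$. The number $\inf v_\nu$ is continuous in $\nu$ and positive at $\nu_1$. It is never zero, because the Omori–Yau principle would then contradict $(P+\nu)v_\nu=1$. So $v_0>0$.

By uniqueness, $v_0$ is invariant under deck transformations, so it defines a function on $M$. The compactness argument above, together with uniqueness, shows that this function and its leafwise derivatives are continuous on $M$. Mollifying in foliation charts gives a smooth $v>0$ with $Pv>0$. Take $\tau=2\log v$. ∎

## 6. Proofs of Theorems A and B

For a metric $G$ and a 1-form $\Theta$, write $R(G,\Theta)=R(G,\operatorname{div}_G+\Theta)$.

A parallel frame of $E$ over a plaque $B$ defines the *model metric* $G=g+\varphi_{ab}\,dy^ady^b$ on $B\times\mathbb R^{\operatorname{rank}E}$. Its scalar curvature is
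$$\operatorname{scal}_g-2\operatorname{div}_g\alpha_\varphi-|\alpha_\varphi|^2-e_g(\varphi).$$
Hence, for $\Theta$ pulled back from $B$,
$$R(G,\Theta)=R(g,\operatorname{div}_g+\alpha_\varphi+\Theta)-e_g(\varphi). \tag{17}$$

We also use the conformal change formula in dimension $n\ge2$. For $G_t=e^{2t\tau/(n-1)}G$ it gives
$$e^{2t\tau/(n-1)}R\big(G_t,(1-t)\,d\tau\big)=R(G,d\tau)+\frac{2t-t^2}{n-1}|d\tau|_G^2 . \tag{18}$$
In particular, if $R(G,d\tau)>0$, then $G_1$ is psc.

### Proof of Theorem B

Apply Theorem C to $(g_0,\operatorname{div}_{g_0})$ and to $E=\mathcal H/F$ with its Bott connection, with $\varepsilon<\min\operatorname{scal}_{g_0}$. We obtain $g=g_1$, $\varphi$ and $\tau$.

Identify $E$ with a complement of $F$ in $\mathcal H$, and put $G^\epsilon=g\oplus\epsilon^{-2}\varphi$. In a chart adapted to both foliations, dilate the coordinates transverse to $F$ inside $\mathcal H$ by $1/\epsilon$ about a given point. As $\epsilon\to0$, the metric $G^\epsilon$ converges smoothly to the model metric, and $\tau$ converges to its restriction to the $F$-plaque. The convergence is uniform in the point.

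By (17), $R(G^\epsilon,d\tau)>0$ for small $\epsilon$. Now (18) gives a psc metric on $\mathcal H$. ∎

For $\mathcal H=TM$ and $\dim M\ge3$, §5.2 is not needed. The first part of Theorem C already gives $R(G^\epsilon,\Theta)>0$ for some 1-form $\Theta$. Integration by parts then shows that $-4\Delta+\operatorname{scal}$ is positive, and hence so is the conformal Laplacian.

### Proof of Theorem A

Call a state *positive* if $R(g,\delta)>0$. Call a triple $(g,\delta,\varphi)$ *positive* if $R(g,\delta)>e_g(\varphi)$.

**Lemma 4.** *Forgetting $\varphi$ is a bijection from the smooth path components of positive triples to those of positive states.*

*Proof.* Surjectivity follows from Theorem C.

For injectivity, take two positive triples, with metrics $\varphi^0$ and $\varphi^1$ on $E$, whose states are joined by a path of positive states. Traverse the path forwards and backwards to get a smooth loop. This loop is a positive state on $M\times S^1$, foliated by the leaves of $F$. Apply Theorem C to it, with $\varepsilon$ smaller than $\min R$ and smaller than $R-e(\varphi^i)$ for both triples.

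At $t=1$ we obtain a path of positive triples. At its two endpoints, the triples $(g_t,\delta_t,\varphi^i)$ stay positive for $0\le t\le1$, because $e_g(\varphi^i)$ is nonincreasing in $g$.

It remains to join two positive triples with the same state. Use the fibrewise geodesic in the space of inner products on $E$. This symmetric space has nonpositive curvature, so $e_g(\varphi)$ is convex along the geodesic. ∎

We use the following constructions from [PZ, §§8.3, 12, 13.5]; see also [Ze].

- A Dirac operator whose restriction to the boundary groupoid is invertible is fully elliptic. It defines $\sigma_{nc}$, and $\operatorname{Ind}$ is the image of $\sigma_{nc}$ under the connecting map.
- These classes are constant along smooth paths of fully elliptic operators, as one sees by applying the construction over $X\times[0,1]$.
- If the metric is psc on $X$, the operator is invertible, $\operatorname{Ind}=0$, and the rho class lifts $\sigma_{nc}$.

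In these constructions, rigidity is used only to prove that the boundary operator is invertible.

The boundary groupoid is the semidirect product $\operatorname{Hol}(M,F)\ltimes E$ [PZ, §13.4]. Suppose an admissible metric has boundary value $g\oplus\varphi$. Then the source fibres of this groupoid are locally isometric to the model metric $G$.

Let $(g,\delta,\varphi)$ be a positive triple, and put $\Theta=\delta-\operatorname{div}_g-\alpha_\varphi$. The Lichnerowicz formula for the boundary Dirac operator can be written as
$$D_\partial^2=(\nabla-\tfrac12\Theta)^*(\nabla-\tfrac12\Theta)+\tfrac14R(G,\Theta).$$
By (17), the last term is bounded below by a positive constant. This is an identity of differential operators on the groupoid, so $D_\partial$ is invertible on the associated Hilbert module.

Thus every admissible extension of $g\oplus\varphi$ has a fully elliptic Dirac operator. The extensions form a convex set. Hence the homotopy class of the extension, and with it the K-theory classes, depend only on the path component of the triple.

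Define $\sigma_{nc}(g_0)$ and $\operatorname{Ind}(g_0)$ using the component that Lemma 4 assigns to $(g_0,\operatorname{div}_{g_0})$. They depend only on the path component of $g_0$.

By Theorem C and the concavity of $R$ in $\delta$, this component contains a triple of the form $(g,\operatorname{div}_g+\alpha_\varphi+d\tau,\varphi)$. Apply (18) with $n=\operatorname{rank}\mathcal A$. It joins this triple, through positive triples, to one whose model metric is psc. The scalar curvature of an admissible metric is smooth on $X$, and along $M$ it equals that of the model. So any admissible extension is psc near $M$. This proves assertions 1 and 2.

Finally, let $G'$ have boundary value $g_0\oplus\varphi'$ and be psc along $M$. By (17), the triple $(g_0,\operatorname{div}_{g_0}+\alpha_{\varphi'},\varphi')$ is positive. By concavity, its state is joined to $(g_0,\operatorname{div}_{g_0})$ through positive states. Lemma 4 shows that $G'$ has the classes $\sigma_{nc}(g_0)$ and $\operatorname{Ind}(g_0)$.

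A rigid metric has $\nabla\varphi'=0$, so its scalar curvature along $M$ is $\operatorname{scal}_{g_0}>0$, and this argument applies to it. The last sentence of assertion 3 follows from the third construction recalled above. ∎
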